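\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\bE}{\mathbf E}
\newcommand{\bF}{\mathbf F}
\newcommand{\bG}{\mathbf G}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title[The Yang--Mills equations on curved space-times]{Global well-posedness of the Yang--Mills equations in the energy space on curved space-times}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a hyperbolic version of Uhlenbeck's gauge fixing theorem for weak solutions of the Yang--Mills equations. It shows that every solution with locally bounded energy has additional space-time regularity. We then adapt a patching argument of Chan and Hong for the Yang--Mills flow to prove that the Cauchy problem is globally well-posed in the energy space on every smooth globally hyperbolic space-time of dimension four. Uniqueness is unconditional and holds on exact domains of dependence.
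\end{abstract}

\maketitle

\section{Introduction}

Let $(\mathcal M,\mathbf g)$ be a smooth globally hyperbolic Lorentzian four-manifold with a smooth spacelike Cauchy hypersurface $\Sigma$. Fix a principal bundle over $\mathcal M$ with compact structure group $G\subseteq SO(l)$. By \cite{BS}, we can write $\mathcal M=\R\times\Sigma$ and $\mathbf g=-N^2dt^2+h_t$, where $\Sigma=\{t=0\}$. The Yang--Mills equations are conformally invariant, so we assume that
\[
\mathbf g=-dt^2+g_t .
\]
In the temporal gauge, a connection over $\mathcal M$ is a path $a(t)$ of connections over $\Sigma$. Its electric and magnetic fields are $\bE=\partial_ta$ and $\bF=F_a$, and the Yang--Mills equations read
\begin{equation}\label{YM}
\partial_t\bE+\Gamma\bE+D_a^*\bF=0,\qquad D_a^*\bE=0 .
\end{equation}
Here $\Gamma=\gamma^{-1}\partial_t\gamma$ and $\gamma^{jk}=\sqrt{\det g}\,g^{jk}$. A smooth solution has energy density $\mathbf e=\frac12(|\bE|^2+|\bF|^2)$. For compactly supported Lipschitz functions $\theta$, it satisfies
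\begin{equation}\label{EI}
\int\theta\,\mathbf e\,dv\,\Big|_{t_0}^{t_1}
=\int_{t_0}^{t_1}\!\!\int\big(\mathbf e\,\partial_t\theta-\langle\bF,d\theta\wedge\bE\rangle+\theta Q\big)\,dv\,dt,
\end{equation}
where $Q$ is a quadratic form in $(\bE,\bF)$ with coefficients linear in $\partial_tg$.

The energy is invariant under gauge transformations $S^*a=S^{-1}aS+S^{-1}dS$, so it controls the connection only after a gauge is chosen. We use the following form of the theorem of Uhlenbeck \cite{U} (see \cite[Chapter 6]{We}).

\medskip
\noindent{\bf Uhlenbeck's theorem.} {\it Let $U\subset\R^3$ be a fixed ball, with a metric $C^1$-close to the Euclidean one. If $a\in H^1(U)$ and $\|F_a\|_{L^2(U)}$ is small, then for some $S\in H^2(U;G)$ the connection $\alpha=S^*a$ satisfies
\[
d^*\alpha=0\ \text{ in }U,\qquad \alpha(\nu)=0\ \text{ on }\partial U,\qquad \|\alpha\|_{H^1(U)}\le C\|F_a\|_{L^2(U)}.
\]}

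On Minkowski space, Eardley and Moncrief \cite{EM} proved global existence for data in $H^2\times H^1$. Klainerman and Machedon \cite{KM2} reached the energy space $H^1\times L^2$ by combining local Coulomb gauges with their null form estimates \cite{KM1}. Oh \cite{Oh} gave another proof based on the Yang--Mills flow. See \cite{ST,Tao} for local results in the Lorenz and temporal gauges. In these works uniqueness is proved in auxiliary space-time classes, or among limits of smooth solutions. For the Maxwell--Klein--Gordon system, Masmoudi and Nakanishi \cite{MN} removed such conditions.

On curved space-times, the basic result is the following theorem of Chru\'sciel and Shatah \cite{CS}: {\it on every smooth globally hyperbolic four-manifold, smooth data satisfying the constraint $D_a^*\bE=0$ generate a global smooth solution.} Their theorem also covers Sobolev data, but with more derivatives than the energy provides. At the level of the energy, Nicolas and Taujanskas \cite{NT} treated the Maxwell-scalar field system on the Einstein cylinder, by conformally patching solutions from Minkowski space. That method needs a conformally flat background. To our knowledge, it has remained open whether the theorem of Klainerman and Machedon holds on the space-times covered by \cite{CS}.

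We answer this question in a class of weak solutions defined by the energy alone. Let $\mathcal A$ be the set of $L^2_\loc$ connections $a$ such that each point has a neighborhood on which $S^*a\in H^1$ for some $G$-valued $S\in H^1$. Then $F_a=SF_{S^*a}S^{-1}\in L^2_\loc$ does not depend on $S$. A pair $(a_0,e_0)\in\mathcal A\times L^2_\loc$ with $D_{a_0}^*e_0=0$ is called {\it finite-energy data}. This includes all $H^1_\loc\times L^2_\loc$ data satisfying the constraint. A {\it weak solution} on an open subset $\mathcal O$ of $[t_0,\infty)\times\Sigma$ is a family $a(t)\in\mathcal A$ which solves \eqref{YM} in distributions and satisfies
\begin{equation}\label{class}
a\in \mathrm{Lip}(I;L^2(U)),\qquad \sup_{t\in I}\|\bF(t)\|_{L^2(U)}<\infty
\end{equation}
on every compact cylinder $I\times\overline U\subset\mathcal O$. No energy inequality is assumed. By \eqref{YM}, $\bE$ is weakly continuous in time, so its initial value is defined.

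\begin{thm}\label{T1}
Let $(a_0,e_0)$ be finite-energy data on $\Sigma$.
\begin{enumerate}
\item[(a)] There is a weak solution on $[0,\infty)\times\Sigma$ with $(a,\bE)(0)=(a_0,e_0)$.
\item[(b)] It is unique. More precisely, let two weak solutions be defined near $J^-(p)\cap\{t\ge0\}$. If their data agree near $J^-(p)\cap\Sigma$, then they agree near $p$.
\item[(c)] The fields $\bE$ and $\bF$ are continuous in time with values in $L^2_\loc$, and \eqref{EI} holds.
\item[(d)] If $(a^k_0,e^k_0)$ are finite-energy data with $(a_0^k,e_0^k,F_{a_0^k})\to(a_0,e_0,F_{a_0})$ in $L^2_\loc$, then $(a^k,\bE^k,\bF^k)(t)\to(a,\bE,\bF)(t)$ in $L^2_\loc$ for every $t\ge0$.
\end{enumerate}
\end{thm}

The same holds for negative times. There is no condition on the size of the data, on the bundle, or on the geometry at infinity. Solutions in other gauges are also covered. Suppose that $A=A_0dt+a$ is a solution with $A\in L^\infty_\loc H^1_\loc$ and $\partial_ta\in L^\infty_\loc L^2_\loc$. Solving $\partial_tS=-A_0S$ with $S(0)=1$ turns it into a weak solution, so it is determined up to gauge by its data.

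We do not claim that the temporal-gauge potential stays in $H^1_\loc$. It is continuous in $H^1$ in the local gauges of the next theorem. After a rescaling, we can work on the ball $U=B_4\subset\R^3$, with a metric defined on $\R\times\R^3$ such that
\begin{equation}\label{metric}
|g-\delta|\le\eta_0,\qquad |\partial_{t,x}^kg|\le C_k\eps\quad(k\ge1),
\end{equation}
where $\eta_0$ is a small absolute constant. Fix $\chi\in C_c^\infty(B_3)$ with $\chi=1$ on $B_{5/2}$, and put $\|f\|_Z=\|f\|_{L^\infty}+\|df\|_{L^3}$.

\begin{thm}\label{T2}
Assume \eqref{metric} with $\eps$ sufficiently small. Let $a$ be a weak solution near $[0,T]\times\overline U$, where $T\ge1$, such that
\begin{equation}\label{small}
\sup_{0\le t\le T}\big(\|\bE(t)\|_{L^2(U)}+\|\bF(t)\|_{L^2(U)}\big)\le\eps .
\end{equation}
Then there is a $G$-valued map $S\in L^\infty H^1\cap\mathrm{Lip}([0,T];L^2(U))$ such that $\alpha=S^*a$ and $s=S^{-1}\partial_tS$ satisfy
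\begin{gather}
d^*\alpha=0\ \text{ in }U,\qquad\alpha(\nu)=0\ \text{ on }\partial U,\qquad\int_Us\,dx=0,\label{Coul}\\
\|\alpha\|_{H^1(U)}+\|\partial_t\alpha\|_{L^2(U)}+\|s\|_{H^1(U)}+\|s\|_{Z(B_{7/2})}\le C\eps\label{G1}
\end{gather}
for almost every $t$. The value $S(0)$ can be chosen to depend only on $a(0)|_U$. Moreover, on every unit interval $I\subset[0,T]$,
\begin{equation}\label{G2}
\|d(\chi\alpha)\|_{X^0(I)}\le C\eps .
\end{equation}
The constant $C$ is independent of $T$.
\end{thm}

The space $X^0$ is defined in Section 2. Estimate \eqref{G2} says that $d(\chi\alpha)$ is a superposition of free waves with data in $L^2\times H^{-1}$.

Our method comes from the work of Chan and Hong \cite{CH}, who proved uniqueness of Struwe's weak solutions \cite{St} of the Yang--Mills flow without assuming irreducibility (see also \cite{CCH}). Two ideas are taken from there. The first is to impose Uhlenbeck's gauge at every time and to give its generator $s$ mean zero. The second is to estimate the difference of the curvatures ball by ball, and to compare gauges through the time integral of the difference of their generators.

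The hyperbolic problem has no smoothing, and this creates two difficulties. First, a weak solution is not known to lie in any space where null form estimates hold. We prove \eqref{G2} through a sublinear inequality between two frequency scales, which can be iterated from a crude initial bound. Second, the gauge condition is elliptic and does not respect causality. We use balls of radius $r$, where the nonlinear errors have relative size $r^{1/2}$, together with an exponential weight of rate $r^{-7/8}$. The leading boundary terms then cancel between neighboring balls, and the true light cone is recovered as $r\to0$.

Section 2 contains the linear and bilinear estimates. In Section 3 we prove Theorem \ref{T2} and construct local weak solutions. In Section 4 we prove uniqueness and complete the proof of Theorem \ref{T1}.

\section{Preliminary results}

The operators $d$ and $d^*$ act in the space variables, $\Div v=\partial_k(\gamma^{jk}v_j)$, and $\Delta$ is the Euclidean Laplacian. We write $J_N$ for convolution in $x$ with a standard mollifier supported in $B_{1/N}$. Whenever \eqref{metric} is assumed, constants depend only on $G$ and the numbers $C_k$, and $\eps$ is small in terms of these.

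\begin{lem}\label{Lgauge}
{\rm (i)} If $a\in\mathcal A$ near a closed ball $\overline U$, then $S^*a\in H^1(U)$ for some $S\in H^1(U;G)$.

{\rm (ii)} Let $a$ satisfy \eqref{class}, and let $S$ be $G$-valued with $dS,\partial_tS\in L^\infty L^2$. Put $\alpha=S^*a$, $s=S^{-1}\partial_tS$, $E=S^{-1}\bE S$ and $F=S^{-1}\bF S$. Then \eqref{YM} is equivalent to
\begin{equation}\label{YMs}
\partial_tE+[s,E]+\Gamma E+D_\alpha^*F=0,\qquad D_\alpha^*E=0 .
\end{equation}
\end{lem}

\begin{proof}
(i) For two local gauges, $T_{ij}=S_i^{-1}S_j$ satisfies $dT_{ij}=T_{ij}(S_j^*a)-(S_i^*a)T_{ij}$. Hence $T_{ij}\in W^{1,6}$, and then $T_{ij}\in H^2\subset C^0$. A continuous cocycle over a ball is trivial. After smoothing the trivialization, we have $T_{ij}=\rho_i\rho_j^{-1}$ with $\rho_i\in H^2$ (cf. \cite[\S3]{U}). The maps $S_i\rho_i$ agree on overlaps and define $S$.

(ii) By mollification and dominated convergence, the weak formulations allow bounded, compactly supported test forms in $H^1_{t,x}$. This class is preserved by conjugation with $S$.
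\end{proof}

For the rest of this section, assume \eqref{metric}. We use the Lorentz space $L^{3/2,1}$. The embedding $H^1\subset L^{6,2}$ and H\"older's inequality give
\begin{equation}\label{prod}
\|fh\|_{L^{3/2,1}}\le C\|f\|_{H^1}\|h\|_{L^2},\qquad \|fh\|_{H^1}\le C\|f\|_{H^1}\|h\|_Z .
\end{equation}
By elliptic $L^p$ theory and real interpolation, the $L^2(U,g_t)$-orthogonal projection onto gradients is bounded on $L^{3/2,1}(U)$, and
\begin{equation}\label{ell}
\|\zeta\|_Z\le C\|\Div d\zeta\|_{L^{3/2,1}}\qquad\text{for }\zeta\in H^1_0(U).
\end{equation}

For a one-form $\cN$ on $\R^3$, define
\[
\|\cN\|_*=\|\cN\|_{L^{3/2}}+\|d\cN\|_{H^{-1}},
\]
and write $L^2_*$ for the corresponding $L^2$ space in time. Multiplication by a cut-off function is bounded in this norm. The function $\zeta=-(1-\Delta)^{-1}\partial_j\cN_j$ satisfies $\|\cN-d\zeta\|_{L^2}+\|\zeta\|_{L^3}\le C\|\cN\|_*$. Integrating the gradient part by parts therefore defines a pairing with
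\begin{equation}\label{pair}
\Big|\int\langle e,\cN\rangle\,dv\Big|\le C\big(\|e\|_{L^2}+\|\Div e\|_{L^{3/2}}\big)\|\cN\|_*
\end{equation}
for compactly supported $e$.

Next, put $\cH^\mu=H^\mu\times H^{\mu-1}$ and
\[
\cL(v,p)=(\partial_tv-p,\ \partial_tp-g^{jk}\partial_j\partial_kv).
\]
For an interval $I$ of length at most one, define
\[
\|v\|_{X^\mu(I)}=\inf_p\big\{\|(v,p)\|_{L^\infty(I;\cH^\mu)}+\|\cL(v,p)\|_{L^1(I;\cH^\mu)}\big\}.
\]
We recall three standard facts.
\begin{enumerate}
\item By Duhamel's formula, the pair $(v,p)$ is continuous in $\cH^\mu$, and the estimates below need only be checked for free waves. If $|I|=1$, the $L^\infty$ norm in the definition can be replaced by the $L^2$ norm.
\item A pseudodifferential operator $K(t)$ of order $m$, depending smoothly on $t$, maps $X^\mu$ to $X^{\mu-m}$. Indeed, its commutator with $g^{jk}\partial_j\partial_k$ has order $m+1$. Applying this to the $\ell^2$-valued operator formed by the Littlewood--Paley projections, and using the energy estimate and Minkowski's inequality, gives $\sum_N\|P_Nv\|_{X^\mu}^2\le C\|v\|_{X^\mu}^2$.
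\item The Strichartz estimate $\|v\|_{L^4(I\times\R^3)}\le C\|v\|_{X^{1/2}}$ holds \cite{MSS,Ta}.
\end{enumerate}

The following estimates are due to Klainerman and Machedon \cite{KM1} in the flat case. Versions with variable coefficients go back to Sogge \cite{So}. We include a proof for time-dependent metrics, using the plane wave method of Klainerman and Rodnianski \cite{KR} and the weight of Alinhac \cite{Al}.

\begin{lem}\label{Lnull}
For functions $u,v$ on $I\times\R^3$,
\[
\|du\wedge dv\|_{L^2L^2}\le C\|u\|_{X^2}\|v\|_{X^1},\qquad
\|du\wedge dv\|_{L^2H^{-1}}\le C\|u\|_{X^1}\|v\|_{X^1}.
\]
\end{lem}

\begin{proof}
For the first estimate, let $u,v$ be real free waves whose data have norm one in $\cH^2$ and $\cH^1$, respectively. By the Lax parametrix \cite[Chapter VIII]{Tay}, $u$ is, up to a bounded term in $L^\infty H^3$, a sum of two terms
\[
\int e^{i|\xi|\varphi_\omega(t,x)}q(t,x,\omega)\,\hat f(\xi)\,d\xi,\qquad \omega=\xi/|\xi| .
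\]
Here $\|f\|_{H^2}\le C$, $\hat f$ vanishes near the origin, $q$ has bounded derivatives, and $\partial_t\varphi_\omega=\pm|d\varphi_\omega|_g$ with $|d\varphi_\omega|\simeq1$. A derivative falling on $q$ produces a term in $L^\infty H^2\subset L^\infty L^\infty$. Thus, up to a bounded one-form, $du$ is a sum of two terms
\[
\int_{S^2}q\,\Phi_\omega(\varphi_\omega)\,d\varphi_\omega\,d\omega,\qquad
\Phi_\omega(\tau)=i\int_0^\infty e^{i\lambda\tau}\lambda^3\hat f(\lambda\omega)\,d\lambda .
\]
By Plancherel's theorem, $\int_{S^2}\|\Phi_\omega\|^2_{L^2(\R)}\,d\omega\le C$.

Fix $\omega$ and drop it from the notation. Let $\Theta(\tau)=\int_{-\infty}^\tau|\Phi|^2$ and $\mathbf n=d\varphi/|d\varphi|$. The energy identity for $v$ with the weight $\Theta(\varphi)$ is
\[
\frac d{dt}\int\Theta(\varphi)\big(v_t^2+|dv|^2\big)
=\pm\int|\Phi(\varphi)|^2\,|d\varphi|\,|dv\mp v_t\mathbf n|^2+O\big(\|\Phi\|_{L^2}^2\big).
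\]
Since $d\varphi\wedge dv=d\varphi\wedge(dv\mp v_t\mathbf n)$, integration in time gives
\[
\|\Phi(\varphi)\,d\varphi\wedge dv\|_{L^2L^2}\le C\|\Phi\|_{L^2}.
\]
Integrating in $\omega$ proves the first estimate.

For the second, decompose $u$ and $v$ dyadically. The term $du_{\le N/8}\wedge dv_N$ has frequency comparable to $N$, so its norm in $L^2H^{-1}$ is at most
\[
CN^{-1}\|u_{\le N/8}\|_{X^2}\|v_N\|_{X^1}\le C\|u\|_{X^1}\|v_N\|_{X^1}.
\]
These terms are almost orthogonal, and the symmetric terms are treated in the same way. For $N\simeq N'$, write $du_N\wedge dv_{N'}=d(u_N\,dv_{N'})$ and use
\[
\|u_N\|_{L^4}\|dv_{N'}\|_{L^4}\le C\|u_N\|_{X^1}\|v_{N'}\|_{X^1}.
\]
Fact (2) allows us to sum.
\end{proof}

For matrix-valued one-forms and $p\in\{2,\infty\}$, set
\begin{gather*}
\cB(v,v')_i=g^{jk}\big(2[v_j,\partial_kv_i']-[v_j,\partial_iv_k']\big),\\
\|v\|_{Y^p(I)}=\|v\|_{L^pH^1}+\|\Div v\|_{L^pH^1}+\|dv\|_{X^0(I)} .
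\end{gather*}

\begin{lem}\label{Lbil}
We have $\|\cB(v,v')\|_{L^2_*}+\|\cB(v',v)\|_{L^2_*}\le C\|v\|_{Y^\infty}\|v'\|_{Y^2}$.
\end{lem}

\begin{proof}
The $L^2L^{3/2}$ bound is H\"older's inequality. The system $(d,\Div)$ is elliptic, so $v=K\,dv+K'\Div v+K''v$ with operators of order $-1$. Thus $v=w+\varrho$, where $w=K\,dv$ is bounded in $X^1$ and $\varrho$ is bounded in $L^pH^2$. Decompose $v'=w'+\varrho'$ in the same way. All terms containing $\varrho$ or $\varrho'$ are bounded in $L^2L^2$ by Sobolev's inequality. It remains to treat $\cB(w,w')$, the other order being identical.

The exterior derivative of its second term is a sum of entries of $d(g^{jk}w_j)\wedge dw_k'$. The second estimate of Lemma \ref{Lnull} applies to these.

For its first term, let $W^j=\gamma^{jk}w_k\in X^1$. Then $\partial_jW^j=\Div v-\Div\varrho\in L^pH^1$. The antisymmetric tensor $\Psi^{jk}=(1-\Delta)^{-1}(\partial_jW^k-\partial_kW^j)$ lies in $X^2$, and
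\[
W^j-\partial_k\Psi^{jk}=(1-\Delta)^{-1}(W^j-\partial_j\partial_kW^k)\in L^pH^2 .
\]
By antisymmetry, $[\partial_k\Psi^{jk},\partial_jw_i']$ is a sum of entries of $d\Psi^{jk}\wedge dw_i'$. It lies in $L^2L^2$ by the first estimate of Lemma \ref{Lnull}.
\end{proof}

\begin{lem}\label{Llin}
Let $W$ be a ball, and suppose that on $I\times W$
\begin{equation}\label{lin}
\partial_tb=e+d\sigma+f,\qquad\partial_te=-d^*db+\cN .
\end{equation}
For $\xi\in C_c^\infty(W)$, the pair $V_\xi=(d(\xi b),\xi\,de)$ satisfies, at almost every time,
\begin{multline*}
\|V_\xi\|_{\cH^0}+\|\cL V_\xi-(0,\xi\,d\cN)\|_{\cH^0}\\
\le C_\xi\big(\|b\|_{H^1(W)}+\|e\|_{L^2(W)}+\|d\sigma\|_{L^2(W)}+\|f\|_{H^1(W)}\big).
\end{multline*}
The constant $C_\xi$ is a multiple of a fixed $C^m$ norm of $\xi$.
\end{lem}

\begin{proof}
The first component of $\cL V_\xi$ is $\xi\,df+d\xi\wedge(e+d\sigma+f)$. The second is $\xi\,d\cN-\xi\,dd^*db-g^{jk}\partial_j\partial_kd(\xi b)$. On the closed form $db$, the operator $dd^*$ is the Hodge Laplacian, whose principal part is $-g^{jk}\partial_j\partial_k$. Hence the third derivatives of $b$ cancel.
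\end{proof}

\section{A hyperbolic gauge fixing theorem and existence of weak solutions}

We first construct the gauge. Its normalization follows \cite[Section 3]{CH}. Since our solution is not smooth, we obtain regularity in time by comparing two time slices directly.

\begin{lem}\label{Lfix}
Under the hypotheses of Theorem \ref{T2}, there is a map $S$ satisfying all its conclusions except possibly \eqref{G2}. In this gauge,
\begin{equation}\label{sys}
\begin{aligned}
\partial_t\alpha&=E+ds+[\alpha,s],\qquad \Div E=-\gamma^{jk}[\alpha_j,E_k],\\
\partial_tE&=-d^*d\alpha+\cB(\alpha,\alpha)+\mathcal R,
\end{aligned}
\end{equation}
where $\mathcal R=\alpha\#\alpha\#\alpha+\partial g\#\alpha\#\alpha-[s,E]-\Gamma E$ and $\#$ denotes a contraction.
\end{lem}

\begin{proof}
For each $t$, Lemma \ref{Lgauge} and Uhlenbeck's theorem give $S(t)\in H^1(U;G)$ such that $\|\alpha(t)\|_{H^1}\le C\eps$ and
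\begin{equation}\label{weakC}
\int_U\gamma^{jk}\alpha_j\partial_k\zeta\,dx=0\qquad\text{for all }\zeta\in H^1(U).
\end{equation}
Let primes denote values at a second time $t'$. Put $v=S^{-1}S'$ and $\beta=S^{-1}(a'-a)S$. Then $\|\beta\|_{L^2}\le C\eps|t-t'|$ and
\begin{equation}\label{dv}
dv=v\alpha'-\alpha v-\beta v .
\end{equation}
Let $\bar v$ be the mean of the matrix $v$, and pair \eqref{dv} with $dv$ in $L^2(g_t)$. By \eqref{weakC} at both times, the term $\bar v\alpha'-\alpha\bar v$ contributes at most $C\eps|t-t'|\|dv\|_{L^2}$. Therefore
\[
\|dv\|_{L^2}\le C\eps\|v-\bar v\|_{L^6}+C\eps|t-t'| .
\]
The Sobolev--Poincar\'e inequality now gives
\begin{equation}\label{orbit}
\|dv\|_{L^2}+\min_{c\in G}\|S'-Sc\|_{L^2}\le C\eps|t-t'| .
\end{equation}

We may multiply each $S(t)$, $t>0$, on the right by a constant in $G$. On a dyadic partition of $[0,T]$, choose these constants successively so that the minimum in \eqref{orbit} is attained at $c=1$ for consecutive times. Refine the partition and use the compactness of $G$. The limit is Lipschitz into $L^2$ on dyadic times, and by \eqref{orbit} it extends to a Lipschitz choice of $S(t)$ for all $t$.

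Now $\|v-1\|_{H^1}\le C\eps|t-t'|$. By \eqref{dv},
\[
\alpha'-\alpha=v^{-1}dv+(v^{-1}\alpha v-\alpha)+v^{-1}\beta v .
\]
Taking difference quotients shows that $\|s\|_{H^1}+\|\partial_t\alpha\|_{L^2}\le C\eps$, and gives the first equation of \eqref{sys}. Also $dS=S\alpha-aS\in L^\infty L^2$. Finally, replace $S$ by $Sc(t)$, where $\partial_tc=-\bar sc$, $c(0)=1$, and $\bar s$ is the mean of $s$. This gives $s$ mean zero and preserves the bounds.

The remaining equations in \eqref{sys} follow by expanding \eqref{YMs} and using $d^*\alpha=0$. Differentiating \eqref{weakC} in time gives
\begin{equation}\label{Neu}
\int_U\gamma^{jk}\big(ds+E+[\alpha,s]+\Gamma\alpha\big)_j\,\partial_k\zeta\,dx=0\qquad\text{for all }\zeta\in H^1(U).
\end{equation}
With the constraint, this implies
\begin{equation}\label{seq}
\Div ds=\gamma^{jk}[\alpha_j,E_k-\partial_ks]-\Div(\Gamma\alpha).
\end{equation}
By \eqref{prod}, the right side has norm at most $C\eps$ in $L^{3/2,1}$. Applying \eqref{ell} to a cut-off of $s$ completes the proof of \eqref{G1}.
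\end{proof}

We now prove Theorem \ref{T2}. The use of time intervals that depend on the frequency goes back to \cite{BC,Ta}.

\begin{proof}[Proof of Theorem \ref{T2}]
Only \eqref{G2} remains. The system \eqref{sys} has the form \eqref{lin} on $W=B_{7/2}$. There, $\|[\alpha,s]\|_{H^1}+\|\mathcal R\|_{L^2}\le C\eps$.

Choose cut-off functions $\chi_0=\chi,\chi_1,\chi_2,\dots$ supported in $W$. We require that $\chi_{k+1}=1$ near the support of $\chi_k$ and that $\|\chi_k\|_{C^m}\le C_m2^{mk}$. Put $V_k=(d(\chi_k\alpha),\chi_k\,dE)$. In this proof, $M_k$ denotes constants bounded by $C^{k+1}$.

With $v=\chi_{k+1}\alpha$, Lemma \ref{Llin} gives
\begin{equation}\label{Vk}
\|V_k\|_{L^\infty\cH^0}+\big\|\cL V_k-\big(0,\chi_k\,d\cB(v,v)\big)\big\|_{L^\infty\cH^0}\le M_k\eps .
\end{equation}
The commutator $[\cL,J_N]$ is bounded on $\cH^0$, uniformly in $N$. For $N\ge1$, define
\[
y_k(N)=1+\eps^{-1}\|\cL J_NV_k\|_{L^2(I;\cH^0)} .
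\]
Since $\cB(v,v)$ is bounded in $L^{3/2}\subset H^{-1/2}$, we have the crude estimate
\begin{equation}\label{crude}
y_k(N)\le M_kN^{1/2}.
\end{equation}
We claim that
\begin{equation}\label{sub}
y_k(N)\le M_k\,y_{k+1}(N^{7/4})^{1/2}.
\end{equation}

Let $K=N^{7/4}$ and $v_K=J_Kv$, so that $\|v-v_K\|_{L^2}\le M_k\eps/K$. Write
\[
\cB(v,v)-\cB(v_K,v_K)=\cB(v-v_K,v)+\cB(v_K,v-v_K).
\]
In the last term, move the derivative off $v-v_K$. The right side is then the sum of a term in $L^1$ and the derivative of a term in $L^{3/2}$, each of norm at most $M_k\eps^2/K$. Hence its $H^{-7/4}$ norm is at most $M_k\eps^2/K$. After we apply $J_N\chi_k\,d$, its $H^{-1}$ norm is at most
\[
M_k\eps^2N^{7/4}/K=M_k\eps^2 .
\]

To estimate $\cB(v_K,v_K)$, divide $I$ into at most $y_{k+1}(K)$ intervals $I_j$ on which
\[
\|\cL J_KV_{k+1}\|_{L^1(I_j;\cH^0)}\le\eps .
\]
Since $dv_K$ is the first component of $J_KV_{k+1}$, we have $\|dv_K\|_{X^0(I_j)}\le M_k\eps$. The function $\Div v=\gamma^{ij}\alpha_i\partial_j\chi_{k+1}$ lies in $L^\infty H^1$, and $[\Div,J_K]$ is uniformly bounded on $H^1$. Thus $\|v_K\|_{Y^\infty(I_j)}\le M_k\eps$. Apply Lemma \ref{Lbil} on each $I_j$ and add the squares of the resulting estimates. This gives
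\[
\|d\cB(v_K,v_K)\|_{L^2(I;H^{-1})}\le M_k\eps^2\,y_{k+1}(K)^{1/2}.
\]
Together with \eqref{Vk}, this proves \eqref{sub}.

Iterate \eqref{sub} $k$ times and then use \eqref{crude}:
\[
y_0(N)\le C^{\sum_{j\le k}(j+1)2^{-j}}\,N^{\frac12(7/8)^k}.
\]
Letting $k\to\infty$ gives $y_0(N)\le C$. Letting $N\to\infty$, we obtain
\begin{equation}\label{V0}
\|V_0\|_{L^\infty(I;\cH^0)}+\|\cL V_0\|_{L^2(I;\cH^0)}\le C\eps,
\end{equation}
which proves \eqref{G2}.
\end{proof}

In particular, $\|\chi\alpha\|_{Y^\infty(I)}\le C\eps$. The same argument applies to the cut-off function $\chi'$, which we now fix with support in $B_2$ and with $\chi'=1$ on $B_{3/2}$.

Theorem \ref{T2} applies near every point to every weak solution. To see this, center coordinates at the point so that $g=\delta$ there. Modify $g$ outside a small neighborhood so that $|g-\delta|\le\eta_0$ everywhere and $g=\delta$ outside a compact set. Then pass to
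\begin{equation}\label{scale}
a_r(t,x)=r\,a(rt,rx),\qquad g_r(t,x)=g(rt,rx).
\end{equation}
The $L^2$ norms of $\bE$ and $\bF$ are multiplied by $r^{1/2}$. Hence \eqref{metric} and \eqref{small} hold with $\eps=C_0r^{1/2}$, where $C_0$ depends on the local energy bound but not on $r$.

\begin{lem}\label{Lenergy}
Every weak solution has $\bE,\bF\in C^0L^2_\loc$ and satisfies \eqref{EI}. In the gauge of Theorem \ref{T2}, $\chi\alpha\in C^0H^1$.
\end{lem}

\begin{proof}
The statements are local, so we use Theorem \ref{T2}. By \eqref{V0}, $V_0$ is continuous in $\cH^0$. The elliptic estimate for $(d,\Div)$ gives $\chi\alpha\in C^0H^1$.

By \eqref{sys}, $\chi E$ is Lipschitz into $H^{-1}$, so $d(\chi E)\in C^0H^{-1}$. The function $\Div(\chi E)$ is bounded in $H^{-1/2}$ and continuous in $H^{-2}$, hence continuous in $H^{-1}$. Therefore $\chi E\in C^0L^2$. Since $S$ is bounded and continuous in $L^2$, the fields $\bE$ and $\bF$ are continuous as well.

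For \eqref{EI}, we may assume that $\theta$ is supported in $B_1$. Let $\alpha_N,E_N,s_N$ be obtained by applying $J_N\chi$ to $\alpha,E,s$, and let $F_N=F_{\alpha_N}$. The forms $\alpha_N$ are bounded in $Y^\infty$ and converge to $\chi\alpha$ in $Y^2$. Also $\Div\alpha_N\to0$ in $L^2H^1(B_2)$. By \eqref{sys}, Lemma \ref{Lbil} and Friedrichs' commutator lemma,
\begin{align*}
\chi'\big(\partial_t\alpha_N-E_N-D_{\alpha_N}s_N\big)&\to0\quad\text{in }L^2H^1,\\
\chi'\big(\partial_tE_N+[s_N,E_N]+\Gamma E_N+D^*_{\alpha_N}F_N\big)&\to0\quad\text{in }L^2_* .
\end{align*}
The calculation that gives \eqref{EI} for smooth solutions applies to $(E_N,F_N)$, with these two errors. The first contributes $o(1)$ because $F_N$ is bounded in $L^\infty L^2$. The second contributes $o(1)$ by \eqref{pair}, because $\Div(\theta E_N)$ is bounded in $L^\infty L^{3/2}$.
\end{proof}

We record a consequence of \eqref{EI}. Let $w_T\ge0$ be a compactly supported Lipschitz function on the slice $t=T$. For $t_0\le t(q)\le T$, define
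\[
w(q)=e^{K(T-t(q))}\max\{w_T(q'):q'\in J^+(q),\ t(q')=T\}.
\]
By global hyperbolicity, $w$ has compact support. The maximum is the value function of the control system $|\dot x|_{g_t}\le1$. It is therefore Lipschitz, and it does not increase along future causal curves. Hence $\partial_tw+|dw|_g\le-Kw$ almost everywhere. For large $K$, \eqref{EI} becomes
\begin{equation}\label{mono}
\int_{t=t_1}w\,\mathbf e\,dv+\int_{t_0}^{t_1}\!\!\int Q_w(\bE,\bF)\,dv\,dt=\int_{t=t_0}w\,\mathbf e\,dv\qquad(t_0\le t_1\le T),
\end{equation}
where $Q_w$ is a nonnegative quadratic form with bounded coefficients. Thus the data bound the energy locally throughout their domain of dependence.

\begin{lem}\label{Lcomp}
Let $a^k$ be weak solutions on $\mathcal O$ such that $a^k,\bE^k,\bF^k$ are locally bounded in $L^\infty L^2$, uniformly in $k$. Then there are a subsequence and a weak solution $a$ such that $(a^k,\bE^k,\bF^k)(t)\rightharpoonup(a,\bE,\bF)(t)$ in $L^2_\loc$ for every $t$.
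\end{lem}

\begin{proof}
Near any point, Theorem \ref{T2} applies at a scale independent of $k$. Both $\alpha^k$ and $S^k$ are bounded in $L^\infty H^1\cap\mathrm{Lip}\,L^2$, and $E^k$ is bounded in $L^\infty L^2\cap\mathrm{Lip}\,H^{-1}$. Along a subsequence, $\alpha^k$ and $S^k$ converge in $C^0L^4$, $E^k$ converges in $C^0H^{-1}$, and $s^k$ converges weakly-$*$ in $L^\infty H^1$. This suffices to pass to the limit in \eqref{YMs}, in $\partial_tS^k=S^ks^k$, and in
\[
a^k=(S^k\alpha^k-dS^k)(S^k)^{-1},\quad\bE^k=S^kE^k(S^k)^{-1},\quad\bF^k=S^kF_{\alpha^k}(S^k)^{-1}.
\]
The limit is a weak solution by Lemma \ref{Lgauge}. A diagonal argument completes the proof.
\end{proof}

\begin{lem}\label{Lex}
Let $\overline\Omega$ be a smooth closed ball in a slice $t=t_0$. Finite-energy data given near $\overline\Omega$ generate a weak solution on the future domain of dependence $D^+(\Omega)$.
\end{lem}

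\begin{proof}
By Lemma \ref{Lgauge}, a time-independent gauge transformation reduces us to $a_0\in H^1(\Omega)$. Choose smooth $a_0^k\to a_0$ in $H^1$ and smooth $\tilde e^k\to e_0$ in $L^2$. Write $D_k=D_{a_0^k}$, and let $D_k\xi^k$ be the orthogonal projection of $\tilde e^k$ onto $D_kH_0^1(\Omega)$. By Kato's inequality, $\|\xi^k\|_{L^6}\le C\|D_k\xi^k\|_{L^2}$. The constraint for $(a_0,e_0)$ gives
\[
\|D_k\xi^k\|_{L^2}^2=\int\langle\tilde e^k-e_0,D_k\xi^k\rangle\,dv+\int\langle e_0,[a_0^k-a_0,\xi^k]\rangle\,dv .
\]
Hence $D_k\xi^k\to0$ in $L^2$. The forms $e_0^k=\tilde e^k-D_k\xi^k$ are smooth in $\Omega$, satisfy the constraint, and converge to $e_0$.

The open set $D(\Omega)$ is globally hyperbolic with Cauchy hypersurface $\Omega$. By \cite{CS}, the data $(a_0^k,e_0^k)$ generate smooth solutions there. Parallel transport along the $t$-lines puts them in the temporal gauge. By \eqref{mono} and $\partial_ta^k=\bE^k$, they satisfy the bounds of Lemma \ref{Lcomp}, which provides the solution.
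\end{proof}

\section{Uniqueness of weak solutions on curved space-times}

Let $a^1,a^2$ be weak solutions, and put
\[
\bG=(\bG_E,\bG_F)=(\bE^2-\bE^1,\ \bF^2-\bF^1).
\]
We first compare the solutions on one ball. Assume that both satisfy the hypotheses of Theorem \ref{T2} and that their data agree on $U$. Choose their gauges with $S^1(0)=S^2(0)$, and set
\[
b=\alpha^2-\alpha^1,\quad e=E^2-E^1,\quad\sigma=s^2-s^1,\quad H=(S^1)^{-1}S^2-1 .
\]
Here superscripts label the solutions, and a hat will denote conjugation by $S^1$, as in $\hat\bG=(S^1)^{-1}\bG S^1$. Define
\begin{align*}
m(t)&=\|\bG\|_{L^2(U)},\\
h(t)&=\|b\|_{L^2(U)}+\|H\|_{H^1(U)}+\|\chi H\|_{L^\infty},\qquad n(t)=m(t)+h(t).
\end{align*}

\begin{lem}\label{Lstat}
For almost every $t$,
\begin{gather}
\|\chi b\|_{H^1}+\|\chi e\|_{L^2}+\|\chi\sigma\|_Z\le Cn,\label{S1}\\
\|\chi(e-\hat\bG_E)\|_{L^2}+\|\chi(db-\hat\bG_F)\|_{L^2}\le C\eps n.\label{S2}
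\end{gather}
Moreover, if $C\eps\le\lambda\le1$, then
\begin{equation}\label{S3}
\int_0^Te^{-2\lambda t}n(t)^2\,dt\le C\lambda^{-2}\int_0^Te^{-2\lambda t}m(t)^2\,dt .
\end{equation}
\end{lem}

\begin{proof}
Put $\varsigma(t)=\|d\sigma\|_{L^{3/2,1}(U)}+\|\chi\sigma\|_Z$. All the quantities in this proof are finite by Theorem \ref{T2}. Since $\sigma$ has mean zero, $\|\sigma\|_{L^2(U)}\le C\|d\sigma\|_{L^{3/2,1}(U)}$.

We have $\partial_tH=Hs^2-s^1H+\sigma$ and $H(0)=0$. The matrices $s^1,s^2$ are skew-symmetric. Hence, as in \cite[Section 4]{CH},
\begin{equation}\label{Hint}
|H(t,x)|\le\int_0^t|\sigma(\tau,x)|\,d\tau .
\end{equation}
Let $\beta=a^2-a^1$, so that $\|\beta(t)\|_{L^2(U)}\le C\int_0^tm$. As in \eqref{dv},
\[
dH-b=H\alpha^2-\alpha^1H-\hat\beta(1+H).
\]
By \eqref{weakC}, $dH$ and $b$ are orthogonal in $L^2(U,g_t)$. Thus
\[
\|dH\|_{L^2}+\|b\|_{L^2}\le C\eps\|H\|_{L^6}+C\|\beta\|_{L^2}.
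\]
Combining this with \eqref{Hint} and Sobolev's inequality gives
\begin{equation}\label{hest}
h(t)\le C\int_0^t(m+\varsigma)\,d\tau .
\end{equation}

Conjugating $E^2$ by $1+H$ yields $E^1+\hat\bG_E$, and similarly for the magnetic fields. Therefore
\[
|e-\hat\bG_E|\le C|H||E^2|,\qquad
|db-\hat\bG_F|\le C|H||F_{\alpha^2}|+C(|\alpha^1|+|\alpha^2|)|b| .
\]
By \eqref{prod}, the first inequality gives
\begin{equation}\label{eest}
\|e\|_{L^{3/2,1}(U)}+\|\chi e\|_{L^2}\le C(m+\eps h).
\end{equation}
Since $\Div b=0$, the second inequality and the elliptic estimate for $(d,\Div)$ give
\[
\|\chi b\|_{H^1}\le Cn+C\eps\|\chi b\|_{H^1}.
\]
Hence $\|\chi b\|_{H^1}\le Cn$, and \eqref{S2} follows.

Subtract the two identities \eqref{Neu}. The result says that $-d\sigma$ is the gradient part of $e+[b,s^2]+[\alpha^1,\sigma]+\Gamma b$. By \eqref{prod} and \eqref{eest},
\[
\|d\sigma\|_{L^{3/2,1}(U)}\le C(m+\eps h)+C\eps\|\sigma\|_{L^2(U)} .
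\]
Next subtract the two equations \eqref{seq}, and apply \eqref{ell} to $\chi\sigma$:
\[
\|\chi\sigma\|_Z\le C\|d\sigma\|_{L^{3/2,1}(U)}
+C\eps\big(\|\chi b\|_{H^1}+\|b\|_{L^2}+\|\chi e\|_{L^2}+\|\chi\,d\sigma\|_{L^2}\big).
\]
Since $\|\chi\,d\sigma\|_{L^2}\le C\varsigma$, the last two estimates imply
\[
\varsigma\le C(m+\eps h).
\]
This completes the proof of \eqref{S1}. Inserting it in \eqref{hest} and applying Gronwall's inequality, we get
\[
h(t)\le C\int_0^te^{C\eps(t-\tau)}m(\tau)\,d\tau .
\]
Young's convolution inequality gives \eqref{S3}.
\end{proof}

The next lemma shows that, up to an error of order $\eps$, the difference $\bG$ obeys the energy identity of a linear Maxwell field. Its left side does not depend on the local gauge.

\begin{lem}\label{Ldiff}
Let $T$ be an integer, and let $I_k=[k,k+1]$. Let $\theta$ be Lipschitz, supported in $[0,T]\times B_1$, and zero at $t=T$. Then
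\begin{multline*}
\Big|\int_0^T\!\!\int\Big(\tfrac12|\bG|^2\partial_t\theta-\langle\bG_F,d\theta\wedge\bG_E\rangle\Big)dv\,dt\Big|\\
\le C\eps\sum_{k=0}^{T-1}\|\theta\|_{W^{1,\infty}(I_k\times B_1)}\int_{I_k}n^2\,dt .
\end{multline*}
\end{lem}

\begin{proof}
By \eqref{sys}, the differences solve \eqref{lin} with
\[
f=[b,s^2]+[\alpha^1,\sigma],\qquad
\cN=\cB(b,\alpha^2)+\cB(\alpha^1,b)+\mathcal R^2-\mathcal R^1 .
\]
On $B_{5/2}$, estimates \eqref{G1}, \eqref{prod} and \eqref{S1} give
\begin{equation}\label{lower}
\|f\|_{H^1}+\|\mathcal R^2-\mathcal R^1\|_{L^2}+\|\cN\|_{L^{3/2}}+\|\Div e\|_{L^{3/2}}\le C\eps n .
\end{equation}
The form $\chi'\cN$ differs from $\cB(\chi'b,\chi\alpha^2)+\cB(\chi\alpha^1,\chi'b)$ by a term of $L^2$ norm at most $C\eps n$. Theorem \ref{T2} and Lemma \ref{Lbil} therefore give, on each $I_k$,
\[
\|\chi'\cN\|_{L^2_*}\le C\eps\big(\|n\|_{L^2(I_k)}+\|\chi'b\|_{Y^2}\big).
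\]
On the other hand, Lemma \ref{Llin}, fact (1) of Section 2 and \eqref{lower} give
\[
\|\chi'b\|_{Y^2}\le C\|n\|_{L^2(I_k)}+C\|\chi'\cN\|_{L^2_*}.
\]
The norm $\|\chi'b\|_{Y^2}$ is finite, by Theorem \ref{T2} applied to each solution. We can thus absorb it and obtain
\begin{equation}\label{Nest}
\|\chi'\cN\|_{L^2_*(I_k)}\le C\eps\|n\|_{L^2(I_k)} .
\end{equation}

Apply $J_N$ to the equations $\partial_t\,db=de+df$ and $\partial_te=-d^*db+\cN$. Multiply them by $\theta J_Ndb$ and $\theta J_Ne$, integrate, and let $N\to\infty$, using Friedrichs' lemma and \eqref{pair}. Since $b$ and $e$ vanish at $t=0$, we find
\begin{multline*}
\int_0^T\!\!\int\Big(\tfrac12\big(|e|^2+|db|^2\big)\partial_t\theta-\langle db,d\theta\wedge e\rangle\Big)dv\,dt\\
=-\int_0^T\!\!\int\Big(\theta\langle db,df\rangle+\langle\theta e,\chi'\cN\rangle+\theta\,\partial_tg\#(e\#e+db\#db)\Big)dv\,dt .
\end{multline*}
By \eqref{pair}, \eqref{S1}, \eqref{lower} and \eqref{Nest}, the right side has the stated bound. On the left, \eqref{S2} allows us to replace $(e,db)$ by $\hat\bG$, with an error of the same size. The resulting integrand is invariant under conjugation.
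\end{proof}

We now add these estimates over a covering by small balls.

\begin{lem}\label{Lcone}
Let $\psi=t+\kappa|x|$ in local coordinates, where $\kappa>0$, and let $\mathcal C=\{t\ge0,\ \psi\le L\}$. Suppose that $|g-\delta|\le\eta_0$ and $|d\psi|_g\le\kappa'<1$ near $\mathcal C$. If two weak solutions are defined near $\mathcal C$ and their data agree near its base, then they agree on $\{t\ge0,\ \psi<L\}$.
\end{lem}

\begin{proof}
Extend the metric to $\R\times\R^3$ and rescale by \eqref{scale}. Put
\[
\eps=C_0r^{1/2},\qquad\lambda=\eps^{1/4},\qquad L_r=L/r .
\]
In this proof, constants may depend on $\kappa$ and $\kappa'$, but not on $r$.

Let $\phi_z$, $z\in\mathbb Z^3$, be translates of one function $\phi_0\in C_c^\infty(B_1)$, with $\sum_z\phi_z=1$. Let $\omega$ be the nonincreasing piecewise linear function that falls from $1$ to $0$ on $[L_r,L_r+1]$. Define
\[
w=e^{-2\lambda\psi}\omega(\psi),\qquad\theta_z=\phi_zw .
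\]
On $I_k\times B_1(z)$, the $W^{1,\infty}$ norm of $\theta_z$ is at most $Ce^{-2\lambda\psi(k,z)}$. It is zero unless $\psi(k,z)\le L_r+C$. For each $z$ with $\theta_z\not\equiv0$, let $T_z$ be the least positive integer after which $\theta_z$ vanishes. In the original variables, the cylinder $[0,T_z]\times\overline{B_4(z)}$ lies within distance $Cr$ of $\mathcal C$, and its base lies within $Cr$ of the base of $\mathcal C$. Hence, for small $r$, Lemmas \ref{Lstat} and \ref{Ldiff} apply on all these cylinders.

Apply Lemma \ref{Ldiff} to $\theta_z$, use \eqref{S3}, and sum over $z$. Since $\sum_z\theta_z=w$, the derivatives of the functions $\phi_z$ cancel. We obtain
\[
\iint\Big(-\tfrac12|\bG|^2\partial_tw+\langle\bG_F,dw\wedge\bG_E\rangle\Big)
\le C\eps\lambda^{-2}\iint_{\psi\le L_r+C}e^{-2\lambda\psi}|\bG|^2,
\]
where all integrals are over $t\ge0$. We have $\partial_tw\le0$ and $|dw|_g\le\kappa'|\partial_tw|$. Thus the integrand on the left is at least $\frac12(1-\kappa')|\partial_tw||\bG|^2$. Also, $|\partial_tw|=2\lambda e^{-2\lambda\psi}$ where $\psi<L_r$. Since $\eps\lambda^{-3}=\eps^{1/4}$, it follows that
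\[
\iint_{\psi\le L_r}e^{-2\lambda\psi}|\bG|^2\le C\eps^{1/4}\iint_{\psi\le L_r+C}e^{-2\lambda\psi}|\bG|^2 .
\]
For small $r$, the part of the right side with $\psi\le L_r$ can be absorbed. Returning to the original variables, we get, for every $L'<L$,
\[
\iint_{\psi\le L'}|\bG|^2\le e^{-2\lambda(L-L')/r}\iint_{L\le\psi\le L+Cr}|\bG|^2 .
\]
The last integral is bounded, and $\lambda/r=C_0^{1/4}r^{-7/8}\to\infty$ as $r\to0$. Hence $\bG=0$ where $\psi<L$. Since $\partial_t(a^2-a^1)=\bG_E$, the solutions agree there.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Part (c) is Lemma \ref{Lenergy}.

{\it Proof of }(b). For $\eta>0$, let $K_\eta$ be the set of points in $\{t\ge0\}$ that can be reached from $p$ by past-directed curves with $|dx/dt|_g\le1+\eta$. The set $K_0=J^-(p)\cap\{t\ge0\}$ is compact. By the Arzel\`a--Ascoli theorem, for small $\eta$ the set $K_\eta$ is compact and lies in any given neighborhood of $K_0$. Fix $\eta$ so small that both solutions are defined near $K_\eta$ and their data agree near $K_\eta\cap\Sigma$.

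Suppose that the support of $a^2-a^1$ meets $K_\eta$. Choose a point $q$ of the intersection with least time, and take coordinates with $x(q)=0$ and $g(q)=\delta$. If $t(q)=0$, Lemma \ref{Lcone} on a small cone gives a contradiction. If $t(q)>0$, then for small $\tau>0$ the ball
\[
\{t=t(q)-\tau,\ |x|\le(1+\eta/2)\tau\}
\]
lies in $K_\eta$. By the choice of $q$, the solutions agree near this ball. Apply Lemma \ref{Lcone} from the time $t(q)-\tau$, with $\kappa=(1+\eta/4)^{-1}$ and $L=\kappa(1+\eta/2)\tau$. Since $L>\tau$, the solutions agree near $q$, which is again a contradiction.

{\it Proof of }(a). Call an open set $\mathcal O\subset[0,\infty)\times\Sigma$ a past set if it contains $J^-(q)\cap\{t\ge0\}$ for every $q\in\mathcal O$. By (b), weak solutions with the given data on different past sets agree on overlaps. Hence there is a largest past set $\mathcal O$ carrying a solution. It contains $\Sigma$ by Lemma \ref{Lex}.

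Suppose that $p\notin\mathcal O$. Choose a point $q$ of least time in the compact set $(J^-(p)\cap\{t\ge0\})\setminus\mathcal O$. Then $t(q)>0$. For $t_0<t(q)$ close to $t(q)$, the set $J^-(q)\cap\{t=t_0\}$ is a smooth closed ball contained in $\mathcal O$. Let $\Omega$ be a slightly larger open ball in this slice, with closure in $\mathcal O$. By Lemma \ref{Lenergy}, the solution induces finite-energy data near $\overline\Omega$. Lemma \ref{Lex} gives a solution on $D^+(\Omega)$. By (b), applied from the time $t_0$, it agrees with the old solution on the overlap. The union $\mathcal O\cup D^+(\Omega)$ is a past set containing $q$, which contradicts maximality.

{\it Proof of }(d). By \eqref{mono}, the solutions $a^k$ satisfy the bounds of Lemma \ref{Lcomp}. By (b), every subsequential limit equals $a$. Hence the whole sequence converges weakly in $L^2_\loc$ at every time.

Apply \eqref{mono} to $a^k$ and to $a$, with $t_0=0$ and $t_1=T$. The right sides converge. Both terms on the left are weakly lower semicontinuous, so each of them converges. In particular,
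\[
\int_{t=T} w_T\,\mathbf e^k\,dv\to\int_{t=T} w_T\,\mathbf e\,dv .
\]
Since $T$ and $w_T$ are arbitrary, $\bE^k$ and $\bF^k$ converge strongly in $L^2_\loc$ at every time. Integrating $\partial_ta^k=\bE^k$ gives the strong convergence of $a^k(T)$.
\end{proof}

\end{document}
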